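\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\e}{\mathbf e}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\allowdisplaybreaks[2]

\begin{document}

\title[Soliton resolution and mass quantization fail for Hartree]{Failure of soliton resolution and of mass quantization for the mass-critical Hartree equation}
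\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove the soliton resolution conjecture and the mass quantization conjecture for the focusing mass-critical Hartree equation in $L^2(\R^3)$. We construct a forward global solution that does not decouple into solitons and radiation along any sequence of times. We also show that the masses which can be concentrated at a finite-time singularity are dense in an interval, and that some of them are not sums of soliton masses.
\end{abstract}
\maketitle

\section{Introduction}
We study the focusing mass-critical Hartree equation in three dimensions,
\begin{equation}\label{H}
i\partial_tu+\Delta u+F(u)=0,\qquad F(u)=(V*|u|^2)u,\qquad V(x)=|x|^{-2},
\end{equation}
with data in $L^2(\R^3)$. The mass is $M(u)=\|u\|_2^2$, and the energy is
\[
E(u)=\tfrac12\|\nabla u\|_2^2-\tfrac14D(u),\qquad D(u)=\int(V*|u|^2)|u|^2\,dx .
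\]
Phase rotations, translations, Galilean boosts and scaling generate a group $G$ of unitary maps $f\mapsto\lambda^{-3/2}e^{i\theta+ix\cdot\xi}f((x-x_0)/\lambda)$. The equation is also invariant under the pseudoconformal transformation
\begin{equation}\label{pc}
u\mapsto|t|^{-3/2}e^{i|x|^2/4t}u(-1/t,x/|t|),\qquad t<0 .
\end{equation}

\begin{definition}[Solution]
A solution on an interval $I$ is a function in $C(I;L^2)\cap L^{10/3}_{\rm loc}(I;L^{10/3})$ that satisfies the Duhamel formula for \eqref{H}.
\end{definition}

\begin{definition}[Soliton]
A soliton is a nonzero, possibly complex-valued, solution $P\in H^1$ of $\Delta P-P+F(P)=0$. We write $\Sigma$ for the set of all finite sums of masses of solitons.
\end{definition}

A soliton has zero momentum, and $\|\nabla P\|_2^2=M(P)=\frac12D(P)$ by the Pohozaev identities. The least soliton mass is $M_*=M(Q)$, where $Q$ is the positive radial ground state; see \cite{MVS,GY}.

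The dynamics is now understood up to the mass $M_*$. Ma, Miao, Rosenzweig and Zheng \cite{MMRZ} proved that all $L^2$ solutions with $M(u)<M_*$ scatter, after the radial result of Miao, Xu and Zhao \cite{MXZ}. Ma, Miao and Zheng \cite{MMZ} then showed that the non-scattering solutions of mass $M_*$ are the solitary waves and their pseudoconformal images. Above $M_*$ the expected picture consists of two conjectures. They originate in the theory of the local Schr\"odinger equation \cite{Tao,Bourgain,MR}, and we state their Hartree versions.

\smallskip
\noindent\emph{Soliton resolution.} If $u$ is global forward in time, then at least along one sequence $t_n\to\infty$,
\begin{equation}\label{SR}
u(t_n)=\sum_{j=1}^Jg_{j,n}P_j+e^{it_n\Delta}u_++o_{L^2}(1).
\end{equation}
Here $J\ge0$, $u_+\in L^2$, the $P_j$ are solitons, and $g_{i,n}^{-1}g_{j,n}$ leaves every compact subset of $G$ when $i\ne j$.

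\smallskip
\noindent\emph{Mass quantization.} Let $u$ blow up at a finite time $T^*$. Call the mass of an atom of a weak limit of $|u(t_n)|^2dx$, where $t_n\to T^*$, a \emph{concentrated mass}. Then every concentrated mass belongs to $\Sigma$. Another form of the conjecture asks that the concentrated masses form a discrete set.
\smallskip

The examples known to us agree with both conjectures. For the four-dimensional Hartree equation they include the blow-up solutions of Krieger, Lenzmann and Rapha\"el \cite{KLR}, and the multisolitons and multi-bubble collisions of \cite{GSW,SW}. For the mass-critical NLS, Merle and Rapha\"el \cite{MR} proved quantization near the ground state. The preprint \cite{Mass} obtains a decomposition into atoms and a regular part at arbitrary mass, each atom carrying at least the ground state mass. Soliton resolution is a theorem for another nonlocal mass-critical model, the equivariant self-dual Chern--Simons--Schr\"odinger equation in a weighted space \cite{KKO}.

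We prove that both conjectures are false for \eqref{H}, in the class of solutions used in \cite{MMRZ,MMZ}.

\begin{theorem}[Failure of soliton resolution]\label{T1}
There is a solution $u$ of \eqref{H} on $[1,\infty)$ such that no weak $L^2$ limit point of $u(t)$, as $t\to\infty$, is zero or of the form $gP$ with $g\in G$ and $P$ a soliton. In particular, \eqref{SR} fails along every sequence $t_n\to\infty$.
\end{theorem}

\begin{theorem}[Failure of mass quantization]\label{T2}
There is an unbounded open set $\mathcal O\subset(M_*,\infty)$ with the following property. For every $M_0\in\mathcal O$ and $\eta>0$ there is a solution $u$ of \eqref{H} on $[-1,0)$ that blows up at $t=0$ and satisfies
\[
M_0-\eta\le\liminf_{t\uparrow0}\int_{|x|\le R}|u(t,x)|^2\,dx\le M(u)\le M_0+\eta\qquad\text{for every }R>0 .
\]
Consequently the concentrated masses are dense in $\mathcal O$, and some of them do not belong to $\Sigma$.
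\end{theorem}

\begin{remark}
The construction uses an infinite train of waves whose total mass is finite and whose total kinetic energy is not. It gives data in the critical space $L^2$, and it leaves both conjectures open for $H^1$ data and for masses close to $M_*$. The dimension enters through the sign of $\Delta|x|^{-2}=2(4-d)|x|^{-4}$. The mechanism is nonlocal, and we make no claim about the NLS.
\end{remark}

\subsection{Outline of the proof}
A very concentrated ground state, which we call the \emph{bubble}, acts on the rest of the solution as a point mass $M_*$. We make the bubble run back and forth along a segment, faster and faster. The rest of the solution then feels the potential of a uniform rod. This potential is not scale invariant, and it has stable bound states with every mass in an interval. Such a state is not a soliton of \eqref{H}. We give it a large angular momentum about the rod, so that it hardly overlaps the bubble. The transformation \eqref{pc} collapses bubble and bound state to one point.

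An isolated bubble cannot move in this way. We turn it around at each end of the segment with a pulse of radiation that focuses next to it. A pulse of mass $A^2$ and width $r$ can transfer momentum $A^2/r$, so the mass needed for a turn is as small as we like. The tidal field of the pulse also acts on the size $L$ of the bubble, roughly by $\ddot L=qL$ with $q>0$. We use this to arrange that $L$ tends to zero, but only in infinite time.

The pulses must be aimed at the bubble, whose path depends on the pulses. We resolve this by a fixed point argument. Given a candidate for the mass distribution of the bubble, we choose the pulses and solve a model equation for the outer field forward in time. We then add a bubble, solve \eqref{H} backward in time, and read off a new candidate. The bubble is controlled by the sharp Gagliardo--Nirenberg inequality and a virial inequality. No spectral information about $Q$ is needed.

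Several tools come from earlier work. Backward integration followed by compactness goes back to Merle \cite{Merle}. The Newtonian motion of Hartree solitons was studied in \cite{FTY,KMR}. We also use the stability argument of Cazenave and Lions \cite{CL}, an inequality of Banica \cite{Banica}, and the smoothing estimates of Burq, Planchon, Stalker and Tahvildar-Zadeh \cite{BPST}.

Section \ref{S2} contains preliminaries. Section \ref{S3} reduces both theorems to one existence statement. Section \ref{S4} treats the outer field, Section \ref{S5} treats the bubble, and Section \ref{S6} completes the proof.

\section{Preliminaries}\label{S2}

\subsection{Notation}
Write $x=(x',x_3)$ and $\e=(0,0,1)$, and let $\mathcal R_\theta$ be the rotation by $\theta$ about the $x_3$-axis. We call $f$ \emph{equivariant} if $f\circ\mathcal R_\theta=e^{i\ell\theta}f$ for all $\theta$. Here $\ell$ is an integer, large in terms of the fixed number $m=10^7$. Implicit constants may depend on $\ell$ and on the mass $\mu$ chosen below, unless we say otherwise. We fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty]$. Set
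\[
\|f\|_*=\|f\|_{L^{6,2}}\lesssim\|\nabla f\|_2,\qquad\|f\|_\circ=\|f\|_*+\||x'|^{-1}f\|_2 .
\]
We have $V\in L^{3/2,\infty}$, and $\nabla V*$ is a multiple of the Riesz transform. The inequalities of H\"older and Young in Lorentz spaces therefore give
\begin{equation}\label{basic}
\begin{gathered}
\|V*(fg)\|_\infty+\|\nabla V*(fg)\|_3\lesssim\min\big(\|f\|_*\|g\|_*,\ \|f\|_{H^1}\|g\|_\infty\big),\\
\|V*(fg)\|_3\lesssim\|f\|_2\|g\|_6,\qquad\|V*|f|^2\|_{H^1}\lesssim\|f\|_{H^1}^2,\qquad D(f)\lesssim\|f\|_3^4 .
\end{gathered}
\end{equation}
In particular \eqref{H} is locally well-posed in $H^1$, and an $H^1$ solution continues as long as its norm stays bounded.

\subsection{Functions close to the ground state}
The sharp Gagliardo--Nirenberg inequality reads
\begin{equation}\label{GN}
D(f)\le2M_*^{-1}M(f)\|\nabla f\|_2^2 .
\end{equation}
We use two classical facts about it \cite{Lions,Lieb,MVS}. An optimizing sequence with fixed $\|f\|_2$ and $\|\nabla f\|_2$ is precompact in $H^1$ up to translations. The modulus of an optimizer is radial about some point.

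Fix smooth, radial, radially nondecreasing weights $a_0,a_1$ that equal $|x|^2$ for $|x|\le2$. We take $a_0$ constant for $|x|\ge3$, and $a_1$ convex with bounded derivatives of every positive order. For $v\in H^1$ put
\begin{equation}\label{quant}
\mathbf j=\im(\bar v\nabla v),\quad L^2=\int a_0|v|^2,\quad\cC=\frac12\int\nabla a_0\,|v|^2,\quad\cD=\frac12\int\nabla a_1\cdot\mathbf j,\quad\Pi=-\frac{2\cD}L .
\end{equation}
Thus $L$, $\cC$ and $\Pi$ measure the size, the center and the speed of contraction of $v$.

\begin{lemma}\label{static}
Let $\eps$ be small. Suppose that $0<L,p\le\eps$, and that with $b=Lp$,
\begin{equation}\label{near}
|M(v)-M_*|\le\eps^{1/4}b^2,\qquad E(v)\le48p^2,\qquad|\cC|\le L^2 .
\end{equation}
Then $\|\nabla v\|_2\sim L^{-1}$, and the following hold.
\begin{enumerate}
\item[(i)] $\int_{|x|\ge RL}(|v|^2+L^2|\nabla v|^2)\lesssim b^2+R^{-m}$ for $R\ge1$.
\item[(ii)] $\int_{|x|\le s}x_ix_j|v|^2=(\frac13\delta_{ij}+o(1))L^2$ for $s\le1$, as $\eps+L/s\to0$.
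\item[(iii)] $\int\chi_0^2|\mathbf j|^2|v|^{-2}\le2E(\chi_0v)+CL^{-2}|M(v)-M_*|$, both for $\chi_0=1$ and for $\chi_0=\chi(|x|)$.
\item[(iv)] $L^2|E'(v)h|\lesssim b(\|h\|_2+L\|\nabla h\|_2)+|M'(v)h|$ for $h\in H^1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda=\|\nabla v\|_2^{-1}$. Most of the mass lies in $|x|\lesssim L$, so $\lambda\lesssim L$. For a suitable $x_0$, the function $g=\lambda^{3/2}v(x_0+\lambda\,\cdot)$ has $E(g)\le Cb^2$ and lies within $o(1)$ in $H^1$ of a compact set of optimizers with radial modulus.

Let $m_R=\int_{|x|\ge R}|g|^2$, with $R$ larger than a fixed constant. Take a partition $\chi_1^2+\chi_2^2=1$ at scale $R$, with $\chi_1=1$ on $|x|\le R$ and $\chi_1=0$ on $|x|\ge2R$. By Hardy's inequality,
\[
\int(V*|\chi_1g|^2)|\chi_2g|^2\lesssim R^{-2}m_R+m_{R/2}\|\nabla(\chi_2g)\|_2^2 .
\]
By \eqref{GN}, $E(\chi_1g)\ge cM(\chi_2g)-Cb^2$ and $E(\chi_2g)\ge\frac14\|\nabla(\chi_2g)\|_2^2$. Localizing the kinetic energy costs $O(R^{-2}m_R)$. Since $m_{R/2}$ is small, we conclude that
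\[
\|\chi_2g\|_{H^1}^2\lesssim b^2+R^{-2}m_R .
\]
Iteration over dyadic $R$ gives $\int_{|x|\ge R}(|g|^2+|\nabla g|^2)\lesssim b^2+R^{-m}$.

Most of the mass of $v$ lies within $O(L)$ of both $0$ and $x_0$, so $|x_0|\lesssim L$. The tail bound and the approximate radial symmetry give $\cC=M_*x_0+o(L)$. Hence $x_0=o(L)$. The region $|x-x_0|\ge R\lambda$ contributes $O(\lambda^2/R)+o(L^2)$ to $L^2$, because $b^2=o(L^2)$. It follows that $L\sim\lambda$, and that (i) and (ii) hold.

For (iii), following \cite{Banica}, let $f=\chi_0v$. The left side equals $\|\nabla f\|_2^2-\|\nabla|f|\|_2^2$. By \eqref{GN} for $|f|$, this is at most $2E(f)+\frac12(1-M_*/M(f))D(f)$.

For (iv), note that $\mathcal J(f)=E(f)+\frac12(M(f)/M_*-1)\|\nabla f\|_2^2$ is a nonnegative polynomial on $H^1$. By Taylor's formula, $\|\mathcal J'\|_{H^{-1}}^2\lesssim\mathcal J$ on bounded sets. Since $\mathcal J(g)\lesssim b^2$, (iv) follows by scaling.
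\end{proof}

\subsection{Equivariant waves in singular potentials}
Let $\cP$ be the set of positive measures of mass $M_*$ on $\{|x|\le4\}$. It is convex, and compact for the distance
\[
\|\sigma-\sigma'\|_\cP=\sup\Big\{\int h\,d(\sigma-\sigma'):\operatorname{Lip}h\le1\Big\}.
\]
For $\sigma\in\cP$ define the axisymmetric potential
\[
W_\sigma(x)=\int K(x,y)\,d\sigma(y),\qquad K(x,y)=\chi\Big(\frac{4|y'|}{|x'|}\Big)\frac1{2\pi}\int_0^{2\pi}V(x-\mathcal R_\theta y)\,d\theta .
\]
If $\sigma$ is carried by the axis, then $W_\sigma=V*\sigma$. Define $\cW$ like $W_\sigma$, with the cutoff replaced by the indicator of $|y'|\le|x'|/2$. With constants independent of $\ell$ and $\sigma$,
\begin{equation}\label{W}
|\nabla^iW_\sigma|\lesssim_i|x'|^{-i}\cW,\quad\cW\lesssim|x'|^{-2},\quad\|\cW\|_{L^{3/2,\infty}}\lesssim1,\quad|\nabla_{x,y}^iK|\lesssim_i|x'|^{-2-i}.
\end{equation}
In particular $|W_\sigma-W_{\sigma'}|\lesssim\|\sigma-\sigma'\|_\cP|x'|^{-3}$.

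Fix $\lambda_1,\lambda_2>0$ and $t_0,y\in\R$. The six operators
\[
Z=(\lambda_1\nabla,\lambda_2J),\qquad J=x-y\e+2i(t-t_0)\nabla,
\]
commute with $i\partial_t+\Delta$. We write $Z^i$ for any product of $i$ of them. Summing over all products with $i\le j$, set
\[
\|h\|_{Z,j}=\sum\|Z^ih\|_2,\qquad\|h\|_X=\|h\|_{L^\infty_tL^2_x}+\big\|\|h\|_\circ\big\|_{L^2_t},\qquad\|h\|_{X^j}=\sum\|Z^ih\|_X .
\]
The angular component of $J$ is $2i(t-t_0)|x'|^{-1}\partial_\theta$. So if $h$ has zero mean on all circles about the axis, then
\begin{equation}\label{hardy}
(\lambda_1+\lambda_2|t-t_0|)\,\||x'|^{-i-1}h\|_2\lesssim\||x'|^{-i}Zh\|_2 .
\end{equation}

\begin{lemma}\label{lin}
Let $\sigma(t)\in\cP$ be piecewise continuous on an interval $I\ni t_1$. Let $W=W_{\sigma(t)}$ and $0\le j\le m$. For equivariant functions the following hold, uniformly in $I$, $\sigma$ and the parameters of $Z$.
\begin{enumerate}
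\item[(i)] The Cauchy problem for $(i\partial_t+\Delta+W)h=S$ has a unique solution in $X$, and
\[
\|h\|_{X^j}\lesssim\|h(t_1)\|_{Z,j}+\int_I\|S\|_{Z,j}\,dt .
\]
\item[(ii)] The model equation
\begin{equation}\label{model}
(i\partial_t+\Delta+W)\phi+F(\phi)=0
\end{equation}
is locally well-posed, and solutions continue as long as their $X$ norm is finite. If $\|\phi\|_X+\|\phi(t_1)\|_{Z,j}\le C_0$, then $\|\phi\|_{X^j}\le C(C_0)$.
\item[(iii)] Let $\|h\|_{X^j}\le C_0$. If $\|\psi(t_1)\|_{Z,j}+\int_I\|S\|_{Z,j}\le\delta$ and $\delta$ is small in terms of $C_0$, then the solution of $(i\partial_t+\Delta+W)\psi+F(h+\psi)-F(h)=S$ exists on $I$, and $\|\psi\|_{X^j}\le C(C_0)\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first recall the multiplier argument behind the estimates of \cite{BPST}. Let $\kappa\ge1$ and $\im k=\beta>0$, and let $g\in L^2(0,\infty)$ solve $-g''+\kappa s^{-2}g-k^2g=f\in C_c^\infty$. Write $g=e^{iks}g_1$, so that $-g_1''-2ikg_1'+\kappa s^{-2}g_1=e^{-iks}f$. Multiply by $se^{-2\beta s}\bar g_1'$, integrate and take real parts:
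\[
\int\Big[(\tfrac12+\beta s)|g_1'|^2+\frac\kappa2\Big(\frac1{s^2}+\frac{2\beta}s\Big)|g_1|^2\Big]e^{-2\beta s}ds\le\|sf\|_2\|e^{-\beta s}g_1'\|_2 .
\]
Hence $\|g/s\|_2\le\kappa^{-1/2}\|sf\|_2$. After a Fourier transform in $x_3$, the angular mode $n$ of $-\Delta$ reduces to this operator with $\kappa=n^2-\frac14$. So on the modes $|n|\ge\ell/2$ the operator $|x'|^{-1}(-\Delta-w)^{-1}|x'|^{-1}$ has norm $O(1/\ell)$, uniformly in $w\notin\R$. By Kato's theory \cite{Kato}, a solution of $(i\partial_t+\Delta)h=S_1+S_2$ with only these modes satisfies
\begin{equation}\label{kato}
\||x'|^{-1}h\|_{L^2L^2}\le C\big(\|h(t_1)\|_2+\|S_1\|_{L^1L^2}+\ell^{-1}\||x'|S_2\|_{L^2L^2}\big),
\end{equation}
where $C$ is absolute.

If $h$ is equivariant and $i\le m$, the modes of $Z^ih$ lie in $[\ell-m,\ell+m]$. By the Leibniz rule, \eqref{W} and \eqref{hardy}, we have $|Z^i(Wh)|\le\cW H$ for $i\le j$, where
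\[
\||x'|^{-1}H\|_2\le C_m\sum_{i\le j}\||x'|^{-1}Z^ih\|_2
\]
and $C_m$ does not depend on $\ell$. For large $\ell$, \eqref{kato} shows that the Duhamel series converges in the norm $\sum\||x'|^{-1}Z^ih\|_{L^2L^2}$. Moreover $\|\cW H\|_{L^{6/5,2}}\lesssim\|\cW^{1/2}\|_{L^{3,\infty}}\||x'|^{-1}H\|_2$. The endpoint Strichartz estimate in Lorentz spaces \cite{KT} now gives (i).

The identities $J(Uh)=UJh+2i(t-t_0)h\nabla U$ and $2i(t-t_0)\nabla(f\bar g)=\bar gJf-f\overline{Jg}$ show that $Z$ obeys the Leibniz rule, up to signs, on $(V*(f\bar g))h$. By \eqref{basic}, this expression is bounded in $L^1L^2$ by $\|f\|_{L^2L^{6,2}}\|g\|_{L^2L^{6,2}}\|h\|_{L^\infty L^2}$. Parts (ii) and (iii) follow from (i) by induction on $j$, after dividing $I$ into intervals on which the known $L^2L^{6,2}$ norms are small.
\end{proof}

\subsection{Bound states of a rod}
Let $\bar\sigma\in\cP$ be the uniform measure on the segment $[-\e,\e]$. Put
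\[
\bar W=V*\bar\sigma,\qquad\cE(f)=E(f)-\tfrac12\int\bar W|f|^2 .
\]
With infima over nonzero equivariant $f\in H^1$, define
\[
\mu_\ell=\inf\frac{2M(f)\|\nabla f\|_2^2}{D(f)},\qquad\mu_\ell'=\inf\frac{2M(f)\big(\|\nabla f\|_2^2-M_*\||x|^{-1}f\|_2^2\big)}{D(f)},\qquad\cE_\mu=\inf_{M(f)=\mu}\cE(f).
\]
Let $\Theta(f)=|M(f)-\mu|+|\cE(f)-\cE_\mu|$.

\begin{lemma}\label{var}
For large $\ell$ we have $\mu_\ell/2\le\mu_\ell'<\mu_\ell$, and $\mu_\ell\to\infty$ as $\ell\to\infty$. Let $\mu'_\ell<\mu<\mu_\ell$. Then the set $\cG$ of minimizers for $\cE_\mu$ is nonempty and compact in $L^2$. Equivariant functions with $\Theta(f)\le1$ are bounded in $H^1$, and $\dist_{L^2}(f,\cG)\to0$ as $\Theta(f)\to0$.
\end{lemma}

\begin{proof}
Let $f$ be equivariant with $\|f\|_2=\|\nabla f\|_2=1$. Then $\||x'|^{-1}f\|_2\le1/\ell$, which gives $\mu_\ell'\ge\mu_\ell/2$. The mass of $f$ in a unit ball at distance $s$ from the axis is at most $C\min(1/s,(1+s)^2/\ell^2)$, with $C$ absolute. By Lions' vanishing lemma \cite{Lions}, $\mu_\ell\to\infty$. For fixed $\ell$, the same lemma shows that a minimizing sequence for $\mu_\ell$ keeps a fixed amount of mass in a unit ball. This ball stays at bounded distance from the axis. After translations along the axis, $\||x|^{-1}f\|_2\ge c>0$ along the sequence. Hence $\mu_\ell'<\mu_\ell$.

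Since $\bar W\in L^{7/4}$, the form $\int\bar W|f|^2$ is weakly continuous on $H^1$ and is $O(\|f\|_2^{2/7}\|\nabla f\|_2^{12/7})$. Also
\begin{equation}\label{eqGN}
E(f)\ge\tfrac12(1-M(f)/\mu_\ell)\|\nabla f\|_2^2 .
\end{equation}
We multiply $\Theta$ by a constant, without changing notation, so that $\Theta\le1$ forces $M(f)\le(\mu+\mu_\ell)/2$. The $H^1$ bound follows. As $R^2\bar W(Rx)\to M_*|x|^{-2}$ and $\mu>\mu_\ell'$, dilating a test function gives $\cE_\mu<0$.

Suppose $\Theta(f_n)\to0$ and $f_n\rightharpoonup\Phi$ in $H^1$. The Brezis--Lieb lemma for $D$ (see \cite{MVS}) gives $\cE(f_n)=\cE(\Phi)+E(f_n-\Phi)+o(1)$. By \eqref{eqGN}, $\cE(\Phi)\le\cE_\mu<0$. With $c^2=\mu/M(\Phi)\ge1$ we get $\cE_\mu\le\cE(c\Phi)\le c^2\cE(\Phi)\le c^2\cE_\mu$. Thus $c=1$, $\Phi\in\cG$, and $f_n\to\Phi$ in $L^2$.
\end{proof}

\section{Reduction to a solution with a moving bubble}\label{S3}

\begin{proposition}\label{main}
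Let $\ell$ be large, $\mu_\ell'<\mu<\mu_\ell$, and $\eta>0$. There are a solution $u=v+\phi$ of \eqref{H} on $[1,\infty)$ and a function $z_*(t)\in[-1,1]$ with the following properties.
\begin{enumerate}
\item[(i)] For all $t$, $\phi(t)$ is equivariant and $\dist_{L^2}(\phi(t),\cG)\le\eta$.
\item[(ii)] As $t\to\infty$, $M(v(t))\to M_*$, and $\int_{|x-z_*(t)\e|\ge R}|v(t)|^2\to0$ for every $R>0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem \ref{T1}]
Take $\eta$ small. Since $v(t)\rightharpoonup0$, every weak limit point $\Phi$ of $u(t)$ is equivariant and has $0<M(\Phi)<\mu_\ell$. Suppose $\Phi=gP$, and let $\xi$ be the boost in $g$. The momentum $M(\Phi)\xi$ of $\Phi$ is rotation invariant, so $\xi$ is parallel to $\e$. Then $e^{-ix\cdot\xi}\Phi$ is equivariant and has zero energy, contrary to \eqref{eqGN}.

If \eqref{SR} held, then along a subsequence at most one of the sequences $g_{j,n}$ would converge, and all other terms would tend weakly to zero. The weak limit would be $0$ or some $gP$.
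\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $\mathcal O$ be the union of the intervals $M_*+(\mu_\ell',\mu_\ell)$ over large $\ell$, and let $M_0=M_*+\mu$. Since $\cG$ is compact, the solution in Proposition \ref{main} satisfies $M(u)=M_0+O(\eta)$ and $\limsup_{t\to\infty}\int_{|x|\ge Rt}|u(t)|^2\le\eta^2$ for every $R>0$. Its image under \eqref{pc} has the stated property, after we rename $\eta$. It blows up because it concentrates mass at the origin.

It remains to show that $\Sigma$ is nowhere dense. Solitons are critical points of the polynomial $E+M/2$ on $H^1$, with critical value $M/2$. The Hessian at a soliton is the identity plus a compact operator. Lyapunov--Schmidt reduction leads to an analytic function of finitely many variables, which is locally constant on its critical set. So $M$ is locally constant on the set of solitons. By separability, $\Sigma$ is countable.

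A sequence of solitons $P_n$ of bounded mass is bounded in $H^1$. By concentration compactness \cite{Lions}, a subsequence is a sum of widely separated translates of profiles $P^j$, plus a term that tends to zero in $L^3$. The profiles are solitons, and they are finitely many because $M(P^j)\ge M_*$. Then $2M(P_n)=D(P_n)\to\sum_jD(P^j)=2\sum_jM(P^j)$. Hence $\Sigma$ is closed. A closed countable set is nowhere dense.
\end{proof}

In the rest of the paper we prove Proposition \ref{main}. Choose $\eta'\in(0,\frac12)$ so that $\Theta(f)\le2\eta'$ implies $\dist_{L^2}(f,\cG)\le\eta/2$. Fix an equivariant $f_{\rm in}\in C_c^\infty$ with $\Theta(f_{\rm in})\le\eta'$. The last parameter is a small $\eps$ with $1/\eps\in\mathbb N$. Implicit constants will not depend on $\eps$, nor on the objects $k$, $N$, $\sigma$ below.

\section{The outer field}\label{S4}

\subsection{The path and the pulses}
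Set $r_k=\eps^{1000^{k+1}}$ for $k\ge-1$, so that $r_{k+1}=r_k^{1000}$, and set $\gamma_k=r_k^{11/10}$. For each integer $n\ge0$ divide $[n,n+1]$ into intervals of length $r_{n-1}$. Call the division points $0=t_0<t_1<\cdots$, and put
\[
\tau_k=t_{k+1}-t_k,\qquad s_k=t_k+\tau_k/2,\qquad I_k=[s_{k-1},s_k].
\]
Then $t_k\le\eps k$ and $r_{k-2}\le\tau_k\le\tau_{k-1}\le\eps$ for $k\ge1$. Let $z_*$ be the piecewise linear function with $z_*(t_k)=(-1)^k$, and let $\sigma_*(t)=M_*\delta_{z_*(t)\e}$. The average of $\sigma_*$ over each $[t_k,t_{k+1}]$ is $\bar\sigma$.

Fix $N\ge1$ and put $T=s_N$. Let $\mathcal X$ be the closed convex set of all $\sigma\in\prod_{k=1}^NC(I_k;\cP)$ such that
\[
\|\sigma(t)-\sigma_*(t)\|_\cP\le\tau_{k-1}^{1/2}\qquad(t\in I_k).
\]
We extend $\sigma$ by $\sigma_*$ outside $[s_0,T]$ and write $W=W_{\sigma(t)}$. At an endpoint of $I_k$, values are taken from the interval under discussion. In this section $\sigma\in\mathcal X$ is arbitrary.

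For $j=0,1$ let $\nu_j=((\ell+j+\frac12)^2-M_*)^{1/2}$, and let $Y_j=x_3^j(x_1+ix_2)^\ell|x|^{-\ell-j}$, a spherical harmonic of degree $\ell+j$. The functions
\[
h_j(t,x)=(1+4it)^{-\nu_j-1}|x|^{\nu_j-1/2}Y_j(x)\,e^{-|x|^2/(1+4it)}
\]
solve $(i\partial_t+\Delta+M_*V)h_j=0$. The axial force that a wave $h$ exerts at the point $y\e$ is
\[
\mathcal F_y(h)=2\int\frac{x_3-y}{|x-y\e|^4}|h|^2\,dx .
\]
By parity only the cross term contributes to $\mathcal F_0(h_0+\kappa h_1)$ for $\kappa\in\R$. Polar coordinates give
\begin{equation}\label{force}
\mathcal F_0(h_0+\kappa h_1)(t)=\kappa\,\mathsf f(t),\qquad\mathsf f(t)=c\,(1+16t^2)^{-3/2}\cos\big((\nu_1-\nu_0)\arctan4t\big),
\end{equation}
with $c>0$. Since $\nu_1-\nu_0\to1$ as $\ell\to\infty$, we have $c_1:=\int_\R\mathsf f>0$.

The following parameters depend continuously on $\sigma$. Let $y(t)=M_*^{-1}\int x_3\,d\sigma(t)$ and $y_k=y(t_k)$. Let $L_k$ be the point of $[\gamma_k\tau_k^2,\gamma_k]$ nearest to $(\int|x-y_k\e|^2d\sigma(t_k))^{1/2}$. Put
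\begin{equation}\label{feedback}
A_k^2=\frac{r_k^2\gamma_{k-1}}{L_k},\qquad\alpha_k=\frac{y(s_k)-y_k}{s_k-t_k}-\frac{y_k-z_*(t_{k-1})}{\tau_{k-1}},\qquad\kappa_k=\frac{r_k\alpha_k}{2c_1A_k^2}.
\end{equation}
Here $\alpha_k$ is the change of velocity that we want at time $t_k$. We have
\[
r_k^{1/2}\le A_k\le r_k^{9/20},\qquad|\alpha_k|\lesssim\tau_k^{-1},\qquad|\kappa_k|\lesssim\frac{r_k^{1/10}}{\gamma_{k-1}\tau_k}\ll1 .
\]
Define
\[
w_k^0(t,x)=A_kr_k^{-3/2}(h_0+\kappa_kh_1)\Big(\frac{t-t_k}{r_k^2},\frac{x-y_k\e}{r_k}\Big).
\]
Let $w_k$ solve $(i\partial_t+\Delta+W)w_k=0$ with $w_k(t_k)=w_k^0(t_k)$, and put $\rho_k(t)=r_k+|t-t_k|/r_k$.

\begin{lemma}\label{pulse}
Drop the index $k$ from $A$, $r$, $\rho$. For $w\in\{w_k,w_k^0\}$, $0\le i\le3$ and $j=0,1$,
\begin{equation}\label{wk}
\begin{gathered}
r^j\|\nabla^jw\|_X\lesssim A,\qquad\||x'|^{-i}w\|_2\lesssim A\rho^{-i},\\
r^j\|\nabla^jw\|_\circ\lesssim A\rho^{-1},\qquad r^j\|\nabla^jw\|_\infty\lesssim A\rho^{-3/2}.
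\end{gathered}
\end{equation}
If $\|h(t)\|_{H^1}\le r_{k-1}^{-1}$ on an interval, then $S=F(h+w_k)-F(h)$ satisfies there
\[
\int\big(r^{-1}\|S\|_2+\|\nabla S\|_2\big)dt\le r^{1/3},\qquad\|S(t)\|_{H^1}\le r^{1/3}|t-t_k|^{-3/2}\quad\text{if }|t-t_k|\ge1 .
\]
\end{lemma}

\begin{proof}
Take $Z=(r\nabla,J/r)$, centered at $(t_k,y_k)$. Lemma \ref{lin}(i) gives $\|w\|_{X^m}\lesssim A$. Then \eqref{wk} follows from \eqref{hardy} and from Sobolev's inequalities, since $J$ is conjugate to $2i(t-t_k)\nabla$ by a unimodular factor.

We estimate the terms of $S$ that are linear, quadratic and cubic in $w_k$ by \eqref{basic}. In the linear terms we place $w_k$ and $r\nabla w_k$ in $L^2$ or in $L^\infty$. For $(V*|w_k|^2)h$ we use $\|V*|w_k|^2\|_3\lesssim A^2/\rho$ or $\|V*|w_k|^2\|_\infty\lesssim A^2/\rho^2$. Its gradient and all remaining terms are covered by the first line of \eqref{basic}. The result is
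\[
r^{-1}\|S\|_2+\|\nabla S\|_2\lesssim\frac1{r_{k-1}^2r}\Big(A\min(1,\rho^{-3/2})+A^2\min(\rho^{-1},\rho^{-3/2})+A^3\rho^{-2}\Big).
\]
This gives the pointwise bound. The time integral is $\lesssim r_{k-1}^{-2}(A+A^2|\log r|+A^3/r)\ll r^{1/3}$.
\end{proof}

\subsection{Stability of the outer field}
Let $\phi_0$ solve \eqref{model} with $\phi_0(0)=f_{\rm in}$. For $1\le k\le N$ let $\phi_k$ solve \eqref{model} with
\[
\phi_k(t_k)=\phi_{k-1}(t_k)+w_k(t_k).
\]
Put $\varrho_k(t)=r_k+r_{k-1}|t-t_k|$.

\begin{proposition}\label{outer}
For $1\le k\le N$ the solution $\phi_k$ exists on $[s_{k-1},k+3]$. On $I_k$ the following hold.
\begin{enumerate}
\item[(i)] $\dist_{L^2}(\phi_k,\cG)\le\eta$ and $\|\phi_k-\phi_{k-1}\|_2\lesssim A_k$.
\item[(ii)] The function $B_k=\phi_k-w_k$ satisfies $\sup_{I_k}\|B_k\|_\circ+\int_{I_k}\|\nabla B_k\|_\circ^2\,dt\lesssim1$.
\item[(iii)] $\||x'|^{-i}\phi_k\|_2+r_k\||x'|^{-i}\nabla\phi_k\|_2\lesssim\varrho_k^{-i}$ for $0\le i<m$.
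\end{enumerate}
The map $\sigma\mapsto\phi_N(T)$ is continuous from $\mathcal X$ to $H^1$ and has precompact range.
\end{proposition}

\begin{proof}
Let $f_k=\phi_k-\sum_{1\le j\le k}w_j$ and $s_{-1}=0$. We prove by induction on $k\ge0$ that
\begin{equation}\label{theta}
\Theta(f_k(t))\le2\eta'\qquad(s_{k-1}\le t\le k+3).
\end{equation}

\emph{Step 1: consequences of \eqref{theta}.} As long as \eqref{theta} holds, $\|f_k\|_{H^1}\lesssim1$. Hence $\|\phi_k\|_X\lesssim1$ on intervals of length at most one, and $\phi_k$ continues. We have
\begin{equation}\label{feq}
(i\partial_t+\Delta+W)f_k+F(f_k)=-\sum_{j\le k}S_j,\qquad S_j=F\Big(f_k+\sum_{i\le j}w_i\Big)-F\Big(f_k+\sum_{i<j}w_i\Big),
\end{equation}
and Lemma \ref{pulse} applies to each $S_j$. By Lemma \ref{lin}(i), with $\lambda_1=1$ and $\lambda_2\to0$, we get $\|\nabla f_k\|_X\lesssim1$ on such intervals.

Let $\Gamma^i$ denote a product of $i$ components of $(x,\nabla)$, where $1\le i\le m$. We claim that
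\begin{equation}\label{high}
\|\Gamma^i\phi_k(t_k)\|_2\le r_k^{-i},\qquad\|\Gamma^i\phi_k(t)\|_2\le\big(C^{1+|t-t_k|}/r_k\big)^i .
\end{equation}
The second bound follows from the first by Lemma \ref{lin}(ii), applied on successive unit intervals with $\lambda_1=\lambda_2$ reduced by a fixed factor each time. The first is clear for $k=0$. For $k\ge1$ it follows from the second bound for $k-1$, because $A_k\ll1$ and $r_k\ll r_{k-1}$.

\emph{Step 2: adding a pulse.} Let $k\ge1$. On $[s_{k-1},k+2]$ the difference $\psi=f_k-f_{k-1}$ vanishes at $t_k$ and solves the equation of Lemma \ref{lin}(iii), with
\[
h=\phi_{k-1}+w_k,\qquad S=F(\phi_{k-1})-F(\phi_{k-1}+w_k).
\]
We use that lemma on unit intervals with $j=1$, $\lambda_1=r_k$ and $\lambda_2\to0$. By Lemma \ref{pulse},
\[
\|\psi\|_2+r_k\|\nabla\psi\|_2\le C^{k+2}r_k^{4/3}\le r_k^{5/4}.
\]
So on this interval $\Theta(f_k)\le\Theta(f_{k-1})+Cr_k^{1/4}$.

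\emph{Step 3: averaging.} Let $n=k+2$ and $t\in[n,n+1]$. There $\sum_j\|S_j\|_{H^1}\le\eps n^{-3/2}$. By \eqref{feq}, $|\frac d{dt}M(f_k)|\lesssim\eps n^{-3/2}$, and
\[
\frac d{dt}\cE(f_k)=\int H(t,y)\,d(\sigma(t)-\bar\sigma)(y)+O(\eps n^{-3/2}),\qquad H=\int\nabla_xK(x,y)\cdot\im(\bar f_k\nabla f_k)\,dx .
\]
By \eqref{high} and the equation, $\|f_k\|_{H^3}+\|\partial_tf_k\|_{H^1}\le r_k^{-4}$. By \eqref{W} and \eqref{hardy}, the function $H$ and its Lipschitz constant in $(t,y)$ are $O(r_k^{-8})$. Now $\int_n^{n+1}\|\sigma-\sigma_*\|_\cP\,dt\lesssim r_{n-1}^{1/2}$, and $\sigma_*-\bar\sigma$ has mean zero on consecutive intervals of length $r_{n-1}$. Since $r_{n-1}=r_{k+1}$, the change of $\Theta(f_k)$ on $[n,t]$ is at most
\[
Cr_{k+1}^{1/2}r_k^{-8}+C\eps n^{-3/2}.
\]
The same computation applies to $f_0$ on $[0,2]$, where its $H^3$ norm is bounded in terms of $f_{\rm in}$ alone. There $\Theta$ changes by at most $C(f_{\rm in})\eps^{1/2}$. The sum of all these increments over $k$ tends to zero with $\eps$. A continuity argument proves \eqref{theta}.

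\emph{Step 4: conclusion.} Part (i) follows from \eqref{theta}, Step 2 and $\sum A_j\ll\eta$. For (ii), write $B_k=f_k+\sum_{j<k}w_j$. On $I_k$ we have $\rho_j\gtrsim\tau_j/r_j$ for $j<k$, so $\|w_j\|_\circ+\|\nabla w_j\|_\circ\lesssim A_j/\tau_j$. This is summable, and Step 1 bounds $f_k$. For (iii), take $Z=(r_k\nabla,r_{k-1}J)$ centered at $(t_k,y_k)$. By \eqref{high} for $k-1$ we have $\|\phi_k(t_k)\|_{Z,m}\lesssim1$. Now apply Lemma \ref{lin}(ii) and \eqref{hardy}.

By \eqref{high}, $\phi_N(T)$ lies in a fixed compact subset of $H^1$. Its continuity in $L^2$, and hence in $H^1$, follows from Lemma \ref{lin}(iii), since $\|(W_\sigma-W_{\sigma'})\phi_k\|_2\lesssim\|\sigma-\sigma'\|_\cP\|\phi_k\|_{H^3}$.
\end{proof}

By (ii), \eqref{hardy} and \eqref{wk}, the function $\bar q=\||x'|^{-2}\phi_k\|_2^2$ satisfies
\begin{equation}\label{ints}
\begin{gathered}
\int_{I_k}\bar q\,dt\lesssim\frac{A_k^2}{r_k^2},\qquad\int_{I_k}|t-t_k|\,\bar q\,dt\lesssim\eps,\\
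\int_{I_k}\big(\bar q^{1/2}+\|\phi_k\|_\circ^2+\varrho_k^2\|\nabla\phi_k\|_\circ^2\big)dt\lesssim\eps^{1/2}.
\end{gathered}
\end{equation}
Indeed, $w_k$ contributes $O(A_k^2/r_k^2)$, $O(A_k^2)$ and $O(A_k)$ to these three integrals, while $B_k$ contributes $O(1)$, $O(\eps)$ and $O(\eps^{1/2})$.

Put $\eps_k=r_{k-1}^{1/40}$, so that $\eps_k^m=r_k^{250}$. On $I_k$ we split
\[
\phi_k=\phi^\flat+\phi^\sharp,\qquad\phi^\flat=\chi\Big(\frac{|x'|}{\eps_k\varrho_k}\Big)\phi_k .
\]
By (iii), the part near the axis is negligible:
\begin{equation}\label{flat}
\||x'|^{-3}\phi^\flat\|_2+\||x'|^{-2}\nabla\phi^\flat\|_2\le r_k^{100}.
\end{equation}

\section{The bubble}\label{S5}

\subsection{The fixed point}
Choose $\lambda,c>0$ so that the function $\tilde v_T=\lambda^{-3/2}e^{-ic|x|^2}Q(x/\lambda)$ has $L=\gamma_N\tau_N$ and $\Pi=\gamma_N$, in the notation \eqref{quant}. Then $E(\tilde v_T)=(\frac18+o(1))\gamma_N^2$. Note that $z_*(T)=0$. For $\sigma\in\mathcal X$ let $u$ be the maximal $H^1$ solution of \eqref{H} with
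\[
u(T)=e^{i\dot z_*(T)x_3/2}\tilde v_T+\phi_N(T).
\]
It is invariant under $\mathcal R_{2\pi/\ell}$. For $t\in I_k$ put
\[
d(t)=\eps_k^3\varrho_k(t),\qquad\chi_t=\chi\Big(\frac{|x'|}{d(t)}\Big)\chi\Big(\frac{|x|}2\Big),\qquad\hat\sigma(t)=\frac{M_*\chi_t|u(t)|^2dx}{\int\chi_t|u(t)|^2}.
\]
To obtain a map of $\mathcal X$ into itself we use the weight
\[
\vartheta(t)=\chi\Big(e^{-r_N^{-5}}\sup_{[t,T]}\|u\|_{H^1}\Big)\,\chi\Big(\frac{M_*}{2\int\chi_t|u|^2}\Big)\,\chi\Big(\frac{2\|\hat\sigma-\sigma_*\|_\cP}{\tau_{k-1}^{1/2}}\Big).
\]
We set $\vartheta=0$ outside the lifespan of $u$, and wherever the second factor vanishes. Then $\vartheta\hat\sigma+(1-\vartheta)\sigma_*$ belongs to $\mathcal X$. By the $H^1$ theory it depends continuously on $u(T)$. By Proposition \ref{outer}, it is a continuous function of $\sigma$ with precompact range. Schauder's theorem gives $\sigma\in\mathcal X$ such that
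\[
\sigma=\vartheta\hat\sigma+(1-\vartheta)\sigma_* .
\]
We fix this $\sigma$, and we shall show that $\vartheta\equiv1$.

\subsection{Decomposition of the solution}
On $I_k$ we write
\[
u=v+\phi_k+\zeta .
\]
The function $\zeta$ collects the pulses of index larger than $k$. It solves $(i\partial_t+\Delta+V*|u|^2)\zeta=0$ on each $I_k$ and vanishes on $I_N$. When we pass from $I_{k+1}$ to $I_k$, we add $\phi_{k+1}(s_k)-\phi_k(s_k)$ to it. Thus $v$ is continuous in $H^1$. Since the potential is real,
\begin{equation}\label{zeta}
\|\zeta\|_2\lesssim\sum_{j>k}A_j\ll r_k^{400}\qquad\text{on }I_k .
\end{equation}

By rotation invariance, the momentum $\int\im(\bar v\nabla v)$ equals $M(v)\beta\e$ for some $\beta(t)\in\R$. Define $z$ and $\tilde v$ by
\[
\dot z=2\beta,\qquad z(T)=0,\qquad\tilde v(t,x)=e^{-i\beta x_3}v(t,x+z\e).
\]
From now on $\mathbf j,L,\cC,\cD,\Pi$ and $E$ refer to $\tilde v$, and $M=M(v)$. Note that $\int\mathbf j=0$. Put
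\[
U=V*|\phi^\sharp|^2,\qquad q=\int\frac{|\phi^\sharp|^2}{|x-z\e|^4}\,dx\le\bar q,\qquad p(t)=\gamma_N+\int_t^TqL\,ds,\qquad b=Lp .
\]

We call $[t_*,T]\subset[s_0,T]$ \emph{good} if $u$ exists on it and if, on its intersection with each $I_k$, the function $\tilde v$ satisfies \eqref{near} and
\begin{equation}\label{boot}
\begin{gathered}
\Pi\ge p/2,\qquad r_k^2\le L\le p\le r_{k-1},\qquad L\le\eps_k^{1/2}d,\\
L|\beta|\le1,\qquad|z-z_*|\le\tau_{k-1}^{3/4}.
\end{gathered}
\end{equation}
All these inequalities are strict at $t=T$. In the next two lemmas we work on a good interval, and integrals over $I_k$ are restricted to it.

Let $\Omega=\{|x-z\e|\ge d\}$, which contains the support of $\phi^\sharp$. Since $(L/d)^m\le r_k^{125}\le b^2$, Lemma \ref{static}(i) and Sobolev's inequality give
\begin{equation}\label{tail}
\|v\|_{L^2(\Omega)}+L\|\nabla v\|_{L^2(\Omega)}\lesssim b,\qquad\|1_\Omega v\|_*+\|\nabla\tilde v\|_{L^2(|x|\ge d)}\lesssim p .
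\end{equation}
Define $\cN$ and $\omega$ by
\begin{gather*}
(i\partial_t+\Delta+U)v+F(v)=-\cN,\\
\omega=1+\bar q^{1/2}+\|\phi_k\|_\circ^2+\varrho_k^2\|\nabla\phi_k\|_\circ^2+r_k^{-60}\|\zeta\|_*^2 .
\end{gather*}

\begin{lemma}\label{source}
We have $\vartheta=1$, and the measure $\sigma-\chi_t|v|^2dx$ has total variation $O(b^2)$. Moreover
\[
\int_{I_k}\|u\|_*^2\,dt\lesssim r_k^{-4},\qquad\int_{I_k}\omega\,dt\lesssim\eps^{1/2},\qquad\|\cN\|_2+L\|\nabla\cN\|_2\lesssim\omega b,\qquad|\dot M|\lesssim\omega b^2 .
\]
\end{lemma}

\begin{proof}
We have $\|v\|_{H^1}+\|\phi_k\|_{H^1}\lesssim r_k^{-2}$. By the Strichartz estimate and \eqref{basic},
\[
\|\zeta\|_{L^2L^{6,2}}\lesssim\|\zeta\|_{L^\infty L^2}\big(r_k^{-4}+\|\zeta\|_{L^2L^{6,2}}^2\big)
\]
on subintervals of $I_k$. By \eqref{zeta} and continuity, $\|\zeta\|_{L^2L^{6,2}}\le r_k^{100}$. Together with \eqref{ints}, this gives the two integral bounds.

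Since $|\frac d{dt}\|\nabla u\|_2|\lesssim\|u\|_*^2\|\nabla u\|_2$, the first factor of $\vartheta$ equals $1$. On the support of $\chi_t$ we have $u=v+\phi^\flat+\zeta$, and $\chi_t=1$ outside $\Omega$. By \eqref{near}, \eqref{flat}, \eqref{zeta} and \eqref{tail}, $\int\chi_t|u|^2=M_*+O(b^2)$, and $\hat\sigma-\chi_t|v|^2dx$ has total variation $O(b^2)$. Hence $\|\hat\sigma-M_*\delta_{z\e}\|_\cP\lesssim L$, and the other two factors equal $1$ as well. So $\sigma=\hat\sigma$.

The equations for $u$, $\zeta$ and $\phi_k$ give
\[
\cN=\big(V*(|u|^2-|v|^2)-U\big)v+\big(V*(|u|^2-|\phi_k|^2)-W\big)\phi_k .
\]
With $U_1=2V*\re(\bar v\phi^\sharp)$, $U_2=V*((1-\chi_t)|v|^2)$ and $U_3=V*(\chi_t|v|^2)-W$, this is
\[
\cN=U_1v+(U_1+U_2+U_3)\phi^\sharp+\cN' .
\]
Here $\cN'$ consists of $-W\phi^\flat$ and of trilinear terms that contain $\phi^\flat$ or $\zeta$. The function $\zeta$ occurs only inside the convolution. So \eqref{basic} and \eqref{flat} give
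\[
\|\cN'\|_{H^1}\lesssim r_k^{-6}\big(r_k^{100}+\|\zeta\|_*+\|\zeta\|_*^2\big)\lesssim\omega b^2 .
\]

Outside $\Omega$ we have $|U_1|+L|\nabla U_1|\lesssim b\,\bar q^{1/2}$, by the Cauchy--Schwarz inequality and the separation of supports. Everywhere, \eqref{basic} and \eqref{tail} give
\[
\|U_i\|_3+L\|\nabla U_i\|_3+L\|U_i\|_\infty\lesssim b(\|\phi_k\|_*+p)\qquad(i=1,2).
\]
Also $L\|\nabla\phi^\sharp\|_\circ\lesssim\|\phi_k\|_\circ+\varrho_k\|\nabla\phi_k\|_\circ$. These bounds and \eqref{tail} show that $U_1v$ and $(U_1+U_2)\phi^\sharp$ are $O(\omega b)$ in the required norm.

Finally, $U_3=V*(\chi_t|v|^2-\sigma)+(V*\sigma-W)$. Both measures are supported in $|y'|\le2d$, while $|x'|\ge\eps_k^{-2}d$ on the support of $\phi^\sharp$. There $W$ is the potential of the rotational average of $\sigma$. Since $\sigma$ is invariant under $\mathcal R_{2\pi/\ell}$, a polynomial in $y'$ of degree less than $m$, with coefficients depending on $y_3$, has the same integral against $\sigma$ and against this average. Taylor's formula in $y'$ therefore gives
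\[
|U_3|+|x'||\nabla U_3|\lesssim(b^2+\eps_k^{2m})|x'|^{-2}\lesssim b^2|x'|^{-2}
\]
on the support of $\phi^\sharp$. Since $b\le\varrho_k$, the norm of $U_3\phi^\sharp$ is $\lesssim b^2(\bar q^{1/2}+\|\nabla\phi_k\|_\circ)\lesssim\omega b$.

In $\dot M=-2\im\int\bar v\cN$ the term $U_1v$ drops out, and the terms with the factor $\phi^\sharp$ are supported in $\Omega$. This gives the last bound.
\end{proof}

\subsection{Motion and size of the bubble}

\begin{lemma}\label{ode}
We have $|\Pi|\lesssim p$, and for almost every $t$,
\begin{gather}
\dot\beta=\mathcal F_z(\phi^\sharp)+O(qL+\omega p),\label{beta}\\
|\dot E|\le70\,p\,qL+C\omega p^2,\qquad|\dot\cC|\lesssim Lp^2+\omega L^2p,\qquad\dot L=-\Pi+O(p^2+\omega Lp),\label{EL}\\
-\dot\Pi\ge qL-C\big(p^3L^{-1}+|M-M_*|L^{-3}+\omega p\big).\label{Pi}
\end{gather}
\end{lemma}

\begin{proof}
Up to a phase depending on time, $\tilde v$ solves the equation of $v$ with the potential $U(x+z\e)-\dot\beta x_3$. Since $L|\beta|\le1$, its source obeys the bounds of Lemma \ref{source}. Lemma \ref{static}(iii) gives $\int|\mathbf j|^2|\tilde v|^{-2}\le100p^2$. In particular $|\cD|\lesssim Lp$.

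By symmetry $\nabla U(z\e)=\mathcal F_z(\phi^\sharp)\e$. Let $\mathbf g(x)=\nabla U(x+z\e)-\nabla U(z\e)$. The matrix $\nabla^2U(z\e)$ has norm at most $6q$ and trace $2q$, and
\[
\mathbf g(x)=\nabla^2U(z\e)x+O(\eps_k^2q|x|)\qquad(|x|\le d).
\]
We also have $\|\nabla U\|_3+L|\nabla U(z\e)|\lesssim\|\phi_k\|_\circ^2\le\omega$. So by \eqref{tail},
\[
\int_{|x|\ge d}|\mathbf g||\mathbf j|\lesssim\omega p^2,\qquad\int_{|x|\ge d}|\mathbf g||\tilde v|^2\lesssim\omega Lp^2 .
\]

Differentiating $\int\mathbf j=0$ gives \eqref{beta}; the source contributes $O(\|\cN\|_2/L)$. By Lemmas \ref{static}(iv) and \ref{source}, $\dot E=\int\mathbf g\cdot\mathbf j+O(\omega p^2)$. The region $|x|\le d$ contributes at most $7q\cdot L\cdot10p$. The continuity equation gives
\[
\dot\cC=\int(\nabla^2a_0-2\,\mathrm{Id})\,\mathbf j+O(L\|\cN\|_2),\qquad\frac d{dt}L^2=2\int\nabla a_0\cdot\mathbf j+O(L\|\cN\|_2).
\]
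Since $\int_{|x|\ge1}|\mathbf j|\lesssim Lp^2$, we obtain \eqref{EL}.

With $n=|\tilde v|^2$, the virial identity reads
\begin{align*}
\dot\cD={}&\int\nabla^2a_1(\nabla\tilde v,\nabla\bar{\tilde v})-\frac14\int n\,\Delta^2a_1+\frac14\iint(\nabla a_1(x)-\nabla a_1(y))\cdot\nabla V(x-y)\,n(x)n(y)\\
&+\frac12\int n\,\nabla a_1\cdot\big(\mathbf g+(\mathcal F_z(\phi^\sharp)-\dot\beta)\e\big)+O(\omega b).
\end{align*}
For the source term we used $\||\nabla a_1|\nabla\tilde v\|_2\lesssim1$, which follows from Lemma \ref{static}(i). Let $\chi_0=\chi(|x|)$. By the convexity of $a_1$ and \eqref{tail}, the first line is at least $4E(\chi_0\tilde v)-Cb^2$. By Lemma \ref{static}(iii) and the Cauchy--Schwarz inequality,
\[
2E(\chi_0\tilde v)+\frac{C|M-M_*|}{L^2}\ge\frac1{L^2}\Big(\int\chi_0^2\,x\cdot\mathbf j\Big)^2\ge\frac{\cD^2}{L^2}-Cp^3 .
\]
By Lemma \ref{static}(ii), \eqref{beta} and $|\int n\nabla a_1|\lesssim L^2$, the second line equals $(\frac23+o(1))qL^2+O(\omega b)$ as $\eps\to0$. Since $b^2\le p^3$, we conclude that
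\[
\dot\cD\ge\frac{2\cD^2}{L^2}+\frac12qL^2-C\Big(p^3+\frac{|M-M_*|}{L^2}+\omega b\Big).
\]
In $-\dot\Pi=2\dot\cD/L-2\cD\dot L/L^2$ the two terms $4\cD^2/L^3$ cancel. This proves \eqref{Pi}.
\end{proof}

\begin{proposition}\label{good}
The interval $[s_0,T]$ is good.
\end{proposition}

\begin{proof}
We use downward induction on $k$. Assume that $[s_k,T]$ is good and that, for $k\le j\le N$,
\begin{equation}\label{ind}
\begin{gathered}
p(s_j)\sim\gamma_j,\qquad L(s_j)\sim\gamma_j\tau_j,\\
z(s_j)-\tau_j\beta(s_j)=z_*(t_j)+O(\tau_j),\qquad z(s_j)=O(\tau_j).
\end{gathered}
\end{equation}
This is true for $k=N$. Let $[t_*,T]$ be good, with $t_*\in I_k$. We show that all the inequalities in \eqref{near} and \eqref{boot} are strict on $[t_*,s_k]$, and that \eqref{ind} holds for $j=k-1$ if $t_*=s_{k-1}$. Since $\vartheta=1$ bounds $u$ in $H^1$, the proposition then follows by continuity. We write $r=r_k$ and $A=A_k$.

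\emph{Step 1: the shape of the bubble.} The function $p$ is nonincreasing, and the numbers $p(s_j)$ decrease faster than geometrically. So Lemma \ref{source} gives
\[
\int_t^T\omega p\,ds\lesssim\eps^{1/2}p(t).
\]
By \eqref{EL} and $\Pi\sim p$,
\begin{equation}\label{Lbar}
L(t)\sim\bar L(t):=L(T)+\int_t^Tp\,ds .
\end{equation}
We integrate the bounds for $\dot M$, $\dot\cC$ and $\dot E$, using $qL=-\dot p$. This gives
\[
|M-M_*|\lesssim\int_t^T\omega b^2\lesssim\eps^{1/2}b^2,\qquad|\cC|\lesssim L^2p,\qquad E\le36p^2 .
\]
For $s\le s'$ we have $L(s)\gtrsim L(s')+(s'-s)p(s')$. By Fubini's theorem,
\[
\int_t^T\frac{|M-M_*|}{L^3}\,ds\lesssim\int_t^T\omega(s')b(s')^2\int_t^{s'}\frac{ds}{L(s)^3}\,ds'\lesssim\int_t^T\omega p\,ds' .
\]
Since $p=-\dot{\bar L}$, the integral of $p/L$ over $I_j\cap[t,T]$ is $O(|\log r_j|)$. As $p\le r_{j-1}$ there, $\int_t^Tp^3/L\le\eps p(t)$. Now \eqref{Pi} gives $\Pi\ge(1-C\eps^{1/2})p$. For small $\eps$, none of the constants in this step depends on those in \eqref{ind}.

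\emph{Step 2: the interval $[t_k,s_k]$.} Here
\[
\bar L(t)=\bar L(s_k)+p(s_k)(s_k-t)+\int_t^{s_k}(s-t)qL\,ds .
\]
The second bound in \eqref{ints} gives $L\sim\gamma_k\tau_k$. The first then gives $p\lesssim\gamma_{k-1}/\tau_k\ll r_{k-1}$.

For $0\le i\le3$ we have
\begin{equation}\label{Fdiff}
\begin{gathered}
|\mathcal F_y(h)-\mathcal F_y(h')|\lesssim\||x'|^{-i}(h-h')\|_2\,\||x'|^{i-3}(|h|+|h'|)\|_2,\\
|\partial_y\mathcal F_y(h)|\lesssim\||x'|^{-2}h\|_2^2 .
\end{gathered}
\end{equation}
We use this with $i=3$ and \eqref{flat}, and then with $i=2$ and Proposition \ref{outer}(ii). By \eqref{beta},
\begin{equation}\label{newton}
\int_{t_*}^{s_k}|\ddot z-2\mathcal F_z(w_k)|\,dt\lesssim1 .
\end{equation}
Now $|\mathcal F_z(w_k)|\lesssim A^2\rho_k^{-3}$, and
\[
\int\rho_k^{-3}dt\lesssim r^{-1},\qquad\int|t-t_k|\rho_k^{-3}dt\lesssim r .
\]
Hence $|\beta|\lesssim r^{-1/10}$ on all of $[t_*,s_k]$, and
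\begin{equation}\label{line1}
z(t)=z(s_k)+\dot z(s_k)(t-s_k)+O(\tau_k)\qquad(t\ge t_k).
\end{equation}
By \eqref{ind}, $|z-z_*|\lesssim\tau_k$ for $t\ge t_k$. Since $\gamma_k\le\eps_k^4r$, all of \eqref{boot} is strict there. So we may assume $t_*\le t_k$.

\emph{Step 3: the turn.} By Lemmas \ref{static} and \ref{source}, $y(t)=z(t)+O(L)$ and $\int|x-y(t)\e|^2d\sigma\sim L^2$. Since $L(t_k)\sim\gamma_k\tau_k$, the truncation in the definition of $L_k$ is inactive, and $L_k\sim L(t_k)$. On $[t_*,s_k]$ we therefore have
\[
|z(t)-y_k|+\|\sigma(t)-M_*\delta_{y_k\e}\|_\cP\lesssim L_k+r^{-1/10}|t-t_k| .
\]
The difference $w_k-w_k^0$ vanishes at $t_k$ and has the source $(M_*V(\cdot-y_k\e)-W)w_k^0$. By Lemma \ref{lin}(i) and \eqref{wk},
\begin{equation}\label{wclose}
\|w_k-w_k^0\|_{X([t_*,s_k])}\lesssim A\big(L_k/r+r^{9/10}\big)\ll A .
\end{equation}
Also $\||x'|^{-2}w\|_{L^2L^2}\lesssim A/r$ for $w=w_k,w_k^0$. By \eqref{Fdiff} with $i=1$ and by \eqref{feedback},
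\[
\int_{t_*}^{s_k}|\mathcal F_z(w_k)-\mathcal F_{y_k}(w_k^0)|\,dt\lesssim\frac{A^2L_k}{r^2}+A^2r^{-1/10}\ll1 .
\]
By \eqref{force} and \eqref{feedback}, $2\mathcal F_{y_k}(w_k^0)=c_1^{-1}\alpha_kr^{-2}\mathsf f((t-t_k)/r^2)$. So for $t\le t_k$, \eqref{newton} gives
\[
\dot z(t)=\dot z(s_k)-\alpha_k+O\big(1+|\alpha_k|(1+|t-t_k|/r^2)^{-2}\big).
\]
In particular $|\beta|\lesssim1/\tau_k$ there. By \eqref{line1}, the first quotient in the definition of $\alpha_k$ is $\dot z(s_k)+O(1)$. Hence
\begin{equation}\label{line2}
z(t)=y_k+\frac{y_k-z_*(t_{k-1})}{\tau_{k-1}}(t-t_k)+O(\tau_{k-1})\qquad(t\le t_k).
\end{equation}
If $t_*=s_{k-1}$, then $\dot z(s_{k-1})$ is within $O(1)$ of the slope in \eqref{line2}. This gives the third relation in \eqref{ind} for $j=k-1$, with a constant that does not depend on those in \eqref{ind}. The third relation for $j=k$ and \eqref{line1} give $y_k=z_*(t_k)+O(\tau_k)$. So \eqref{line2} yields $|z-z_*|\lesssim\tau_{k-1}$, and in particular the fourth relation.

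\emph{Step 4: the new rate of contraction.} For $t_*\le t\le t_k$ and $t\le s\le s_k$, \eqref{Lbar} gives $L(s)\lesssim L_k+p(t)|s-t_k|$. By \eqref{ints} and \eqref{feedback},
\[
p(t)\le p(s_k)+CL_kA^2r^{-2}+C\eps p(t),\qquad\text{so}\qquad p(t)\lesssim\gamma_{k-1}.
\]
For the reverse bound, let $t_k\le s\le t_k+r^2$. Then $L(s)\sim L_k$ and $|z(s)-y_k|\ll r$. On the set $\{|x'|\ge r,\ |x-y_k\e|\le2r\}$ we have $\phi^\sharp=w_k+B_k$. The $L^2$ norm of $w_k^0$ on this set is $\gtrsim A$, and that of $B_k$ is $\lesssim r\ll A$. By \eqref{wclose}, $q(s)\gtrsim A^2r^{-4}$. Thus $p(t_k)\gtrsim L_kA^2r^{-2}=\gamma_{k-1}$.

We have shown that, for $t\le t_k$,
\[
p(t)\sim\gamma_{k-1},\qquad L(t)\sim L_k+\gamma_{k-1}(t_k-t),
\]
with constants independent of those in \eqref{ind}. This gives the first two relations in \eqref{ind} for $j=k-1$. It also gives $L\lesssim\eps_k^4\varrho_k=\eps_kd$, $L\ll p\ll r_{k-1}$ and $L|\beta|\ll1$. All the inequalities in \eqref{boot} are therefore strict.
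\end{proof}

\section{Passage to the limit}\label{S6}

\begin{proof}[Proof of Proposition \ref{main}]
For each $N$, Section \ref{S5} provides a solution $u^N$ on $[s_0,s_N]$. Here $s_0<1$ and $s_N\to\infty$. By Lemma \ref{source}, the sequence $u^N$ is bounded in $L^\infty L^2\cap L^2L^{6,2}$ on each compact time interval. By \eqref{basic}, $V*|u^N|^2$ is bounded in $L^2L^3$, and $F(u^N)$ is bounded in $L^1L^2\cap L^2L^{6/5}$. The local smoothing estimate \cite{CS} bounds $u^N$ in $L^2_tH^{1/2}_{\rm loc}$.

Along a subsequence, therefore, $u^N(t)\rightharpoonup u(t)$ in $L^2$ for every $t$, and $u^N\to u$ in $L^2_{\rm loc}$ of spacetime. Mass at distance $R$ contributes only $O(R^{-2})$ to the potential. So $V*|u^N|^2\rightharpoonup V*|u|^2$ in $L^2_{\rm loc}$, and $F(u^N)\to F(u)$ in distributions. The limit solves \eqref{H} and has $F(u)\in L^1_{\rm loc}L^2$. By the Strichartz estimates it is a solution in our sense.

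Fix $t\in I_k$ and write $u^N(t)=v^N+\phi_k^N+\zeta^N$. Along a further subsequence the three terms converge weakly. Let $\phi(t)$ be the limit of $\phi_k^N$. It is equivariant. It lies within $\eta$ of $\cG$, by Proposition \ref{outer}(i) and the compactness of $\cG$. The limit of $\zeta^N$ has norm at most $r_k$.

The functions $v^N$ are bounded in $H^1$. By \eqref{boot} and \eqref{tail}, they have mass $M_*+O(r_{k-1})$ in the ball of radius $\tau_{k-1}^{3/4}+\eps_k^3$ about $z_*(t)\e$, and mass $O(r_{k-1})$ outside it. By Rellich's theorem and lower semicontinuity, the same is true of their limit. Since $k\to\infty$ as $t\to\infty$, the function $v=u-\phi$ satisfies (ii).
\end{proof}

\end{document}
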